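\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\eps{\varepsilon}
\def\D{\mathcal D}
\def\U{\mathcal U}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\N{\mathcal N}
\def\ff{\mathbf f}
\def\ss{\mathbf s}
\def\dd{\mathsf d}

\begin{document}

\title[Spiked solutions in dimension three]{Spiked solutions for the Brezis--Nirenberg problem in dimension three: arbitrary domains below the ground state threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem $-\Delta u=u^5+\lambda u$, $u\in H^1_0(\Omega)$, on an arbitrary smooth bounded domain $\Omega\subset\R^3$. We prove that it has infinitely many sign-changing solutions for every $0<\lambda\le\lambda_*$, the range in which the Brezis--Nirenberg infimum is not attained. The same holds for every $\lambda$ outside the spectrum at which the Robin function is positive. In particular, a nontrivial solution exists for every $\lambda\in(0,\lambda_1)$. No symmetry, convexity or nondegeneracy is assumed. The solutions concentrate at one or two interior points as their number of bubbles grows, with $\lambda$ fixed.
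\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a smooth bounded domain and let $\lambda>0$. Consider the Brezis--Nirenberg problem
\begin{equation}\label{BN}
-\Delta u=u^5+\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega ,
\end{equation}
whose solutions are the critical points of
\[
E(u)=\frac12\int_\Omega(|\nabla u|^2-\lambda u^2)-\frac16\int_\Omega u^6 .
\]
We write $\lambda_1$ for the first Dirichlet eigenvalue and $S$ for the best Sobolev constant.

In dimensions $N\ge4$, the analogous critical problem has a positive solution for every $\lambda\in(0,\lambda_1)$ \cite{BN} and a nontrivial one for every $\lambda>0$ \cite{CFP,HLWW}. It has infinitely many if $N\ge7$ \cite{DS}. As $\lambda\to0$, there are solutions concentrating at critical points of the Robin function \cite{Han,Rey}. Pistoia and Tavares \cite{PT}, whose paper is our starting point, obtained such spikes for critical Schr\"odinger systems in dimension four. In those constructions the size of a spike results from a balance between the Robin function, which shrinks it, and the term $\lambda u$, which spreads it.

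In dimension three this balance fails. There is a threshold $\lambda_*\in(0,\lambda_1)$ such that
\[
S_\lambda:=\inf\Big\{\int_\Omega|\nabla u|^2-\lambda u^2:\ \|u\|_6=1\Big\}
\]
equals $S$ for $\lambda\le\lambda_*$ and is smaller for $\lambda>\lambda_*$. For $\lambda<\lambda_1$, it is attained exactly when $\lambda>\lambda_*$ \cite{BN,Druet}. In a ball $\lambda_*=\lambda_1/4$, and there is no positive solution for $\lambda\le\lambda_*$. Positive spikes have been constructed when $\lambda$ approaches special values \cite{DDM,MS}, and least energy solutions exist to the left of each eigenvalue \cite{CP}.

Whether any nontrivial solution exists in the ball below $\lambda_1/4$ is the first question in Brezis' list of open problems \cite{Brezis}. Sun, Wei and Yang \cite{SWY1} answered it by finding infinitely many solutions in the ball, for every $\lambda>0$. Their construction uses the reflection symmetries of the ball. In \cite{SWY2} they treat small $\lambda$ with less symmetry. They point out that general domains remain a challenge, and ask whether infinitely many solutions exist in every strictly star-shaped domain \cite[Section 1]{SWY1}.

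\medbreak

Our first result settles the whole range below the threshold, in every domain.

\begin{theorem}\label{main1}
Let $\Omega\subset\R^3$ be any smooth bounded domain. For every $0<\lambda\le\lambda_*$, problem \eqref{BN} has a sequence of sign-changing solutions whose energies tend to $+\infty$.
\end{theorem}

To state the second, suppose that $\lambda$ is not an eigenvalue. Write the Dirichlet Green function of $-\Delta-\lambda$ and its Robin function as
\[
G(x,x')=\frac1{4\pi|x-x'|}-H(x,x'),\qquad \tau(x)=H(x,x).
\]
The function $\tau$ is smooth. It differs from the Robin function of $-\Delta$ by a bounded function, so it tends to $+\infty$ at $\partial\Omega$.

\begin{theorem}\label{main2}
Assume that $\lambda>0$ is not an eigenvalue and that $\tau>0$ in $\Omega$. For every large odd $n$, problem \eqref{BN} has a sign-changing solution $u_n$ with $E(u_n)=\frac n3S^{3/2}+O(1)$. Moreover, there are points $x_n\in\Omega$ such that
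\[
\tau(x_n)\to\min_\Omega\tau,\qquad \int_{\Omega\setminus B(x_n,n^{-1/5})}u_n^6\to0 .
\]
\end{theorem}

When $\tau$ is negative somewhere, a solution can be found by a classical variational argument. This gives the following existence statement.

\begin{corollary}\label{cor}
In every smooth bounded domain of $\R^3$, problem \eqref{BN} has a nontrivial solution for every $\lambda\in(0,\lambda_1)$. Between two consecutive eigenvalues it has one for all $\lambda$, with at most one exception.
\end{corollary}

We do not treat the eigenvalues themselves, and we do not prove multiplicity when $\min\tau<0$. Thus the question of \cite{SWY1} is answered here for $\lambda\le\lambda_*$, without star-shapedness, but not for every $\lambda$.

\begin{example}[Star-shaped domains]
If $\Omega$ is strictly star-shaped and $\lambda$ is small, there is no positive solution \cite{BN}, while Theorem \ref{main1} gives infinitely many sign-changing ones. In the ball they differ from those of \cite{SWY1}, which concentrate near the boundary.
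\end{example}

\begin{example}[Above the first eigenvalue]
Let $e_1$ be the normalized first eigenfunction. As $\lambda\downarrow\lambda_1$, the function $\tau-e_1^2/(\lambda-\lambda_1)$ stays within a bounded distance of the Robin function of $-\Delta$. So Theorem \ref{main2} applies in a right neighborhood of $\lambda_1$, in every domain.
\end{example}

Let us describe the proof. We start from the configuration of del Pino, Musso, Pacard and Pistoia \cite{DMPP}: on the sphere, a positive constant is crossed by a ring of $n$ negative bubbles. We replace \emph{one} bubble of the ring by a fixed sign-changing entire solution, seen from a point close to its nodal set. We then send to infinity a point lying \emph{between two bubbles of the ring}, and place the resulting cluster in $\Omega$.

The modified bubble carries a dipole. This gives it much more $L^2$ mass than its interaction with the ring would suggest. In the natural unit of energy of the ring, the dipole produces a term $-\gamma t^6$, where $t$ is the rescaled size of the cluster and $\gamma>0$. The domain produces $2\pi\tau(\bar x)t$, where $\bar x$ is its position. Hence the balance behind \cite{Rey,PT} is restored at fixed $\lambda$, with $1/n$ as the small parameter. At $\lambda=\lambda_*$, where $\tau$ vanishes somewhere, we use two clusters of opposite signs.

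Looking at a sign-changing solution from its nodal set, to gain decay, is an idea of \cite{SWY1}. The circulant structure of the linearized ring was exploited by Musso and Wei \cite{MW}; here we need, and prove, estimates uniform in $n$. The use of the number of bubbles as a parameter goes back to Wei and Yan \cite{WY}.

Section \ref{sec:prel} introduces the approximate solutions, Section \ref{sec:red} carries out the reduction, and Section \ref{sec:exp} expands the reduced energy. The theorems are proved in Section \ref{sec:proofs}. Four auxiliary lemmas are proved in Appendix \ref{sec:app}.

\section{The reduction argument: preliminaries}\label{sec:prel}

From now on $\lambda$ is not an eigenvalue, and $K=(-\Delta-\lambda)^{-1}:H^{-1}(\Omega)\to H^1_0(\Omega)$. Since $G-\cos(\sqrt\lambda|x-x'|)/(4\pi|x-x'|)$ is smooth,
\begin{equation}\label{Hexp}
H(x,x')-\frac{\lambda}{8\pi}|x-x'|\ \text{ is locally of class }C^{2,1}\text{ in }\Omega\times\Omega .
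\end{equation}

\subsection{The sphere}
Let $\Sp$ be the unit sphere of $\mathbb C\times\R^2$, and set
\[
L=-\Delta_\Sp+\tfrac34,\qquad \kappa(y,y')=|y-y'|^{-1},\qquad \Gamma(t)=(e^{it},0),\qquad o=\Gamma(0).
\]
The kernel of $L^{-1}$ is $\kappa/4\pi$. The constant $u_*=(3/4)^{1/4}$ solves $Lu=u^5$, and the null space of $L-5u_*^4=-\Delta_\Sp-3$ consists of the linear functions.

We identify all tangent spaces with $\R^3$ by a smooth orthonormal frame, whose first vector $e$ equals $\Gamma'(0)$ at $o$. Let $\iota_\xi:\R^3\to\Sp$ be the inverse stereographic projection with $\iota_\xi(0)=\xi$ and $d\iota_\xi(0)=\mathrm{Id}$. Given $\bar x\in\Omega$, $\varrho>0$, $O\in SO(3)$ and $\omega\in\Sp$, put
\[
\Psi(\iota_\omega x)=\bar x+\varrho\,\frac{Ox}{|x|^2},\qquad J(y)=\frac{\sqrt\varrho}{|y-\omega|},
\qquad\text{so that}\quad|\Psi y-\Psi y'|=J(y)J(y')|y-y'| .
\]
We identify a function $u$ on $\R^3$ with $J\,u\circ\Psi$ on $\Sp$, and a source $f$ with $J^5f\circ\Psi$. The variable, $x$ or $y$, indicates which version is meant. This preserves $\int u^6$ and $\int fu$, turns $-\Delta$ into $L$, and identifies $u_*$ with a standard bubble centered at $\bar x$. Moreover,
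\begin{equation}\label{charge}
\int_{\R^3}f\,dx=4\pi\sqrt\varrho\,(L^{-1}f)(\omega).
\end{equation}

\subsection{The building blocks}
Call a solution $q\in\D^{1,2}(\R^3)$ of $-\Delta q=q^5$ \emph{nondegenerate} if every finite energy solution of $-\Delta Z=5q^4Z$ is the derivative of $q$ along a one-parameter group of conformal maps. The standard bubble $3^{1/4}(1+|x|^2)^{-1/2}$ is nondegenerate \cite{BE}. We also use the following result.

\begin{theorem}[\cite{DMPP,MW}]
There is a nondegenerate sign-changing solution $Q\in\D^{1,2}(\R^3)$ of $-\Delta Q=Q^5$.
\end{theorem}

Fix such a $Q$. It corresponds to a smooth function on the sphere. For $g\in SO(4)$, let $q_g$ be the solution on $\R^3$ obtained by rotating this function by $g$. At infinity,
\[
q_g=\frac{M}{|x|}+\frac{D\cdot x}{|x|^3}+O(|x|^{-3}),\qquad M=\frac1{4\pi}\int q_g^5,\quad D=\frac1{4\pi}\int x\,q_g^5 .
\]
Up to constant factors, $M$ and $D$ are the value and the gradient of the rotated function at the pole. When $D\neq0$, set
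\[
b(g)=-\frac1{8\pi|D|^{4/3}}\iint|x-x'|\,q_g^5(x)\,q_g^5(x') .
\]
If $M=0$, integration by parts gives $b=|D|^{-4/3}\int q_g^2$.

By the Hopf lemma, $Q$ has a zero at which its gradient does not vanish. Hence
\[
\mathcal S=\{g:\ M=0,\ D\in(0,\infty)\,e\}
\]
is a nonempty manifold. On it $b$ is positive and tends to $+\infty$ as $D\to0$. So $b|_{\mathcal S}$ has compact sublevel sets and a minimum $b_0>0$. Near a compact part of $\mathcal S$, we use as coordinates on $SO(4)$ a point $\varsigma\in\mathcal S$, the number $M/|D|^{1/3}$, and the direction of $D$. We let the direction vary through rotations of $\R^3$, so that $b(g)=b(\varsigma)+O(M)$.

A \emph{satellite} with center $\xi$, scale $\delta$ and profile $q$ is the solution $U$ of $LU=U^5$ given by
\[
U(\iota_\xi x)=(1+|x|^2/4)^{1/2}\delta^{-1/2}q(x/\delta).
\]
Its \emph{charge} is $a=\delta^{1/2}M$ and its \emph{dipole} is $d=\delta^{3/2}D$. A satellite with the standard profile has $d=0$ and is determined by $(\xi,a)$. One with profile $q_g$ is determined by $(\xi,a,d,\varsigma)$.

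\subsection{The outer equation}
Let $n$ be a large odd integer, and set
\[
h=\frac{2\pi}n,\qquad \kappa_h=(|y-y'|^2+h^2)^{-1/2},\qquad
\Sigma_k=\sum_{l=1}^{n-1}\frac{h\cos(klh)}{2\sin(lh/2)} .
\]
Note that $\Sigma_0=2\log n+O(1)$. If $p$ is small in $L^{10}(\Sp)$, the implicit function theorem gives a unique $w$, uniformly close to $u_*$, and a unique linear function $\ell$ such that
\begin{equation}\label{outer}
Lw=(w-p)^5+\ell,\qquad w\perp\text{linear functions}.
\end{equation}
We write $\U=w-p$ and $\N=\frac12\int wLw-\frac16\int\U^6$.

For $p^0=\sigma\int_0^{2\pi}\kappa_h(\cdot,\Gamma(t))\,dt$, the solution $w^0=u_*+O(\sigma)$ is invariant under $O(2)\times O(2)$. Hence $\ell^0=0$, and $\nabla w^0=0$ on $\Gamma$. By the intermediate value theorem we can fix $\sigma\sim u_*/(2\log n)$ so that
\begin{equation}\label{sigma}
w^0=\sigma\Sigma_0\quad\text{on }\Gamma .
\end{equation}
We set
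\[
\mu=\sigma^2h,\qquad \eps=\mu^{1/5}.
\]
The notation $A\lesssim B$ means $A\le C(\log n)^CB$. Thus $h\lesssim\eps^5\lesssim h$. Bounds written with $C$ or $O(\cdot)$ contain no hidden logarithms.

\subsection{The approximate solution}
The \emph{ring variables} are $v=(\alpha_j,s_j,z_j)_{j\in\mathbb Z/n}$, with $\alpha_j,s_j\in\R$ and $z_j\in\R^2$, subject to
\begin{equation}\label{gauge}
s_0=0,\qquad z_0=0,\qquad \textstyle\sum_jz_j\sin(jh)=0 .
\end{equation}
They define charges and points
\[
a_j=\sigma h(1+\alpha_j),\qquad y_j=\big(\sqrt{1-h^2|z_j|^2}\,e^{ih(j+s_j)},\,hz_j\big).
\]
We write $|j|$ for the distance to $0$ in $\mathbb Z/n$, and $|\cdot|_2$ for the $\ell^2$ norm. Hats denote unitary Fourier coefficients, indexed by $|k|<n/2$. With $\hat\beta_k=ikh\hat s_k-\hat\alpha_k$ and $\Lambda_k=\log(2+n/(1+|k|))$, define
\begin{align*}
\|v\|^2&=|\alpha|_2^2+|s_{\cdot+1}-s_\cdot|_2^2+|z_{\cdot+1}-z_\cdot|_2^2,\\
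\|v\|_*^2&=|\alpha|_2^2+\Lambda_0|\hat\alpha_0|^2+\sum_{k\ne0}\Lambda_k|\hat\beta_k|^2+\sum_k\Lambda_kh^2(1+k^2)|\hat z_k|^2 .
\end{align*}
Then $\|v\|\le C\|v\|_*$ and $|s_j|+|z_j|\le C|j|^{1/2}\|v\|$. We always assume $\|v\|_*\le n^{-1/20}$.

For $\eta,\dd\in\R^3$, write $\dd=(\dd_1,\dd_\perp)$ with $\dd_1=\dd\cdot e$, and set
\begin{align*}
\Theta(\eta)&=\frac1{|\eta|}+\sum_{l\in\mathbb Z\setminus\{0\}}\Big(\frac1{|\eta-le|}-\frac1{|l|}\Big),\\
\G(\eta,\dd)&=\zeta(3)\big(2\dd_1^2-|\dd_\perp|^2\big)-\frac{\lambda}{8\pi}\,\frac{|\dd|^{4/3}}{|\eta|^4\,\Theta(\eta)^4}.
\end{align*}
By Lemma \ref{lem:G}, $\G$ has a nondegenerate critical point $(\eta_*,\dd_*)$ with $\eta_*\in(1,2)e$, $\dd_*\in(0,\infty)e$, $\Theta(\eta_*)>0$ and $\G(\eta_*,\dd_*)<0$.

The \emph{slow variables} are $\ss=(\bar x,t,O,\eta,\dd,\varsigma)$. They range in a fixed compact set on which $\bar x\in\Omega$, $t>0$, and $(\eta,\dd)$ is close to $(\eta_*,\dd_*)$. They determine $\Psi$ through
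\[
\omega=\iota_o(h\eta),\qquad \varrho=\frac{h\eps t}{\Theta(\eta)^2}.
\]

For $j\ne0$, let $U_j$ be the standard satellite with center $\xi_j=y_j$ and charge $a_j$. To define $U_0$, let
\begin{equation}\label{dipole}
d=\sigma h^2\sqrt\eps\;b(\varsigma)^{3/2}t^3\,\dd\in T_o\Sp,\qquad \xi_0=\exp_o(-d/a_0),
\end{equation}
and let $d_0$ be the parallel transport of $d$ to $\xi_0$. Then $U_0$ is the satellite with data $(\xi_0,a_0,d_0,\varsigma)$. The scales satisfy
\[
\delta_j\asymp\mu h\quad(j\neq0),\qquad \delta_0\asymp h\eps^2,
\]
and the profile of $U_0$ has $M\asymp\eps^{3/2}$.

Fix $c_0>0$ so small that the balls of radius $4c_0h$ centered at $\omega$ and at the $\xi_j$ are disjoint. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Set $r_j=|y-\xi_j|$ and
\begin{gather*}
B_j=\{r_j<2c_0h\},\qquad \Sp'=\{|y-\omega|>c_0h/2\},\qquad
\chi_\omega=1-\chi\Big(\frac{|y-\omega|}{c_0h}\Big),\\
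V_j=\chi\Big(\frac{r_j}{c_0h}\Big)U_j,\qquad V=\sum_jV_j .
\end{gather*}
Note that $\Psi(\Sp')\subset B(\bar x,C\eps)$. Let $w,\ell$ solve \eqref{outer} with $p=\sum_ja_j\kappa_h(\cdot,\xi_j)$. The source of a \emph{cluster} and the approximate solution are
\begin{equation}\label{ansatz}
\ff=\chi_\omega Lw-V^5,\qquad W=K\ff .
\end{equation}

We use $m=1$ or $m=2$ clusters. If $m=2$, each has its own variables $(\ss^i,v^i)$ and its own copy of $\Sp$, the points $\bar x^1,\bar x^2$ stay a fixed distance apart, and $W=K(\ff^1-\ff^2)$. We write the estimates for one cluster and indicate where the other enters.

\subsection{Derivatives with respect to the parameters}
A velocity $(\dot\ss,\dot v)$ is \emph{admissible} if $|\dot\ss|\le1$ and $\|\dot v\|\le1$. It may move a satellite much faster than its own scale. We therefore differentiate along a flow that carries the satellites.

For an admissible velocity,
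\[
|\dot\xi_j|\le C\sqrt h,\qquad |\dot\xi_i-\dot\xi_j|\le C|\xi_i-\xi_j|,
\]
and the same holds with $\omega$ among the centers. On the ball of radius $3c_0h$ around each of these points, let $\hat X$ be the infinitesimal rotation of $\Sp$ that carries the point and its frame. Extend $\hat X$ to a tangent field with $|\hat X|\le C\sqrt h$ and $|\nabla\hat X|\le C$.

Let $X$ be the velocity of $\Psi(y)$ when $y$ moves with velocity $\hat X(y)$. It is an infinitesimal similarity outside $\Psi(\Sp')$. It is uniformly Lipschitz, since $\hat X$ differs from the rotation chosen at $\omega$ by $O(|y-\omega|)$. We cut $X$ off outside a fixed neighborhood of $\bar x$, and add the fields of the clusters.

Let $\D=\partial+X\cdot\nabla$, where $\partial$ is the derivative with respect to the parameters. On $\Sp'$ this is $\partial+\hat X\cdot\nabla$. On kernels, $\D$ acts in both variables. We write
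\[
f=O_*(g)\quad\text{if}\quad |f|+|\D f|\lesssim g\ \text{ for all admissible velocities}.
\]
For numbers, $\D=\partial$. Such bounds can be multiplied, and they can be integrated because $\partial\int f=\int(\D f+f\operatorname{div}X)$.

The cutoffs on $\Sp$ are annihilated by $\D$. The functions $\D J$, $\D\kappa$, $\D\kappa_h$, $\D H$ and $\D G$ obey the same size bounds as $J,\kappa,\kappa_h,H,G$. So do their derivatives in a variable lying in some $B_j$, where $\hat X$ is rigid. Finally, $|V_j|+|\D V_j|\le C\bar V_j$, where
\[
\bar V_j=\Big(\frac{a_j}{\delta_j+r_j}+\frac{|d_j|}{(\delta_j+r_j)^2}\Big)1_{B_j},
\qquad \int\bar V_j^4\le C\delta_j .
\]
For $j=0$ this uses $|\dot M|\le C|M|$.

\section{Reduction to a finite dimensional problem}\label{sec:red}

We first record the effect of a satellite on a test function $\varphi$, which may depend on the parameters. By Taylor's formula,
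\begin{equation}\label{moment}
\int V_j^5\varphi=4\pi(a_j+d_j\cdot\nabla)\varphi(\xi_j)+O_*\big(h^3|\varphi|+h^4|\nabla\varphi|+\mathsf e_j|\nabla^2\varphi|\big).
\end{equation}
Here the bounds on $\varphi$ and $\D\varphi$ are taken over $B_j$, $\mathsf e_j=h^5$ for $j\ne0$, and $\mathsf e_0=h^{7/2}$. The first two errors come from the cutoff, since $U_j=O_*(h/r_j)$ for $r_j\ge c_0h$. The last is the second moment, which is $O_*(\delta_j^{5/2})$. For the same reason,
\begin{equation}\label{self}
L^{-1}V_j^5=U_j+O_*(h^2)\quad\text{for }r_j\le3c_0h,
\end{equation}
and both $\int V_j^6$ and $\int V_j^5L^{-1}V_j^5$ equal the constant $\int U_j^6$ up to $O_*(h^3)$.

In the Euclidean variables write $\ff=\ff'-f_0$, where $f_0=V_0^5$. Since $J(\xi_j)\asymp\sqrt{\eps/h}\,(1+|j|)^{-1}$,
\begin{equation}\label{mass}
\int|\ff'|\,dx+\Big|\int f_0\,dx\Big|\lesssim\sqrt{h\eps},\qquad
\int|x-\Psi\xi_0|\,|f_0|\,dx\lesssim\eps^{9/2}.
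\end{equation}
These bounds also hold with $\D f+f\operatorname{div}X$ in place of $f=\ff',f_0$. Recall that $\sqrt{h\eps}\lesssim\eps^3$.

\begin{lemma}\label{lem:W}
Let $\rho=\min_jr_j$.
\begin{enumerate}
\item[(i)] Outside the sets $\Psi(\Sp')$, $W=O_*(\sqrt{h\eps}/|x-\bar x|)$, where $\bar x$ is the nearest center.
\item[(ii)] On $\Sp'$, $W=\U-V+\psi$, with $\U=O_*(1)$ and
\[
\psi=O_*\big(h^2(h+\rho)^{-2}+h\eps|y-\omega|^{-1}\big).
\]
\item[(iii)] On $B_j$, $\psi_j:=W+V_j=O_*(\theta_j+r_j/h)$, with $\sum_j\theta_j^2\lesssim1$.
\end{enumerate}
Consequently $\int_{\Sp'}\psi^2=O_*(h^2)$ and $\sum_j\int\bar V_j^4(\psi_j^2+|\D\psi_j|^2)\lesssim h\eps^2$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{mass}. The same bounds give $\int H(x,x')\ff(x')\,dx'=O_*(\sqrt{h\eps})$ near $\bar x$, and the potential of the other cluster has the same size there. Multiplying by $J$, we obtain
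\[
W=L^{-1}\ff+O_*(h\eps/|y-\omega|)\quad\text{on }\Sp'.
\]
By Lemma \ref{lem:outer}, $w$, $p$ and $Lw$ are $O_*(1)$, and $\ell=O_*(\sqrt h)$. Hence
\[
L^{-1}(\chi_\omega Lw)=w+O_*\big(h^3/(h+|y-\omega|)\big).
\]
By \eqref{moment} and \eqref{self}, the function $a_j\kappa_h(\cdot,\xi_j)-L^{-1}V_j^5+V_j$ is $O_*(h^3(h+r_j)^{-3})$ if $j\neq0$, and $O_*(h^2(h+r_0)^{-2})$ if $j=0$. Summing,
\begin{equation}\label{bracket}
p-L^{-1}V^5+V=O_*\big(h^2(h+\rho)^{-2}\big)\quad\text{on }\Sp,
\end{equation}
which proves (ii).

On $B_j$, Lemma \ref{lem:outer} gives $w=\sigma\Sigma_0+O_*(\sqrt h)$. The potential of the other satellites has gradient $O_*(1/h)$, and $V_j-L^{-1}V_j^5=O_*(r_j/h+h^2)$. Therefore
\[
\psi_j=\sigma\Sigma_0-\sum_{i\ne j}a_i\kappa(y_i,y_j)+O_*\Big(\frac{r_j}h+\sqrt h+\frac1{1+|j|}\Big).
\]
The last error accounts for the dipole, the displacement of $\xi_0$, and the regular part of $G$. The first two terms equal $\sigma\,\partial F/\partial\alpha_j$, with $F$ as in Lemma \ref{lem:ring}. By that lemma, this sequence and its derivative have $\ell^2$ norm $\lesssim1$. This proves (iii).

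The last assertion follows from $\int\bar V_j^4\le C\delta_j$ and from $\int\bar V_j^4r_j^2\lesssim h^5$ for $j\ne0$.
\end{proof}

We add an index $*$ for the main bubble, and set
\[
U_*=u_*,\qquad \bar V_*=1_{\Sp'},\qquad A_*=\sqrt5\,u_*^2\chi_\omega,\qquad A_j=\sqrt5\,V_j^2 .
\]
Let $\mathcal H$ be the Hilbert sum of copies of $L^2(\Sp)$, one for each index of each cluster. Define
\[
T:H^1_0(\Omega)\to\mathcal H,\quad T\phi=(A_j\phi)_j,\qquad
\mathcal Z=\bigoplus_jU_j^2\ker(L-5U_j^4)\subset\mathcal H .
\]
Let $\Pi$ be the orthogonal projection onto $\mathcal Z$.

\begin{lemma}\label{lem:linear}
For $n$ large, $\sum_j\int\bar V_j^4\phi^2\le C\|\phi\|_{H^1_0}^2$. For each $f\in H^{-1}$ there is a unique $(\phi,c)\in H^1_0\times\mathcal Z$ with
\[
(-\Delta-\lambda-T^*T)\phi=f+T^*c,\qquad \Pi T\phi=0,
\]
and $\|\phi\|_{H^1_0}+\|c\|\le C\|f\|_{H^{-1}}$. Moreover, $TKT^*=\mathrm{Id}+o(1)$ on $\mathcal Z$.
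\end{lemma}

\begin{proof}
Let $\mathcal A=\bigoplus_j5U_j^2L^{-1}U_j^2$. By conformal invariance, each block is unitarily equivalent to one of two fixed compact operators. Thus $\ker(\mathrm{Id}-\mathcal A)=\mathcal Z$, and $\mathrm{Id}-\mathcal A$ is uniformly invertible on $\mathcal Z^\perp$. We claim that
\[
\|TKT^*-\mathcal A\|\to0 .
\]

The kernel of $K$ on $\Sp'$ is $\kappa/4\pi-JHJ$. The part containing $H$, and the blocks joining two clusters, have norm at most $C\sum_j\|A_jJ\|_2^2\lesssim\eps^3$. In the diagonal blocks of the remaining part, the cutoffs change the weights by $o(1)$ in $L^3$. By the Hardy--Littlewood--Sobolev inequality, they change the operators by $o(1)$.

The block joining satellites $i\ne j$ has Hilbert--Schmidt norm at most $C\sqrt{\delta_i\delta_j}/(h|i-j|)$. The one joining $*$ and $j$ has norm at most $C\sqrt{\delta_j}$. Use Schur's test for $i,j\notin\{0,*\}$, and the $\ell^2$ norm for the other two rows and columns. The off-diagonal part then has norm $\lesssim\sqrt h$, which proves the claim.

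The same estimates apply to the weights $\bar V_j^2$, which are bounded in $L^3$. Since the Green function of $-\Delta$ lies between $0$ and $1/(4\pi|x-x'|)$, they give the first assertion, and in particular $\|T\|\le C$.

With $g=T\phi$, the linear problem is equivalent to
\[
g-TKT^*(g+c)=TKf,\qquad g\in\mathcal Z^\perp,\ c\in\mathcal Z,
\]
together with $\phi=K(f+T^*(g+c))$. This is a small perturbation of the uniformly invertible map $(g,c)\mapsto(\mathrm{Id}-\mathcal A)g-c$.
\end{proof}

\begin{proposition}\label{prop:phi}
For $n$ large there is $\phi\in H^1_0(\Omega)$, of class $C^1$ in the parameters, such that
\[
\Pi T\phi=0,\qquad E'(W+\phi)\in T^*\mathcal Z,\qquad \|\phi\|_{H^1_0}\lesssim\sqrt h\,\eps .
\]
The reduced energy $\widetilde E=E(W+\phi)$ satisfies $\widetilde E=E(W)+O_*(h\eps^2)$.
\end{proposition}

\begin{proof}
The term $\chi_\omega\ell$ in $\ff$ belongs to $T^*\mathcal Z$. Thus $E'(W)=-R$ modulo $T^*\mathcal Z$, where
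\[
R=W^5+V^5-\chi_\omega\U^5\ \text{ on }\Sp',\qquad R=W^5\ \text{ elsewhere}.
\]
Let $B$ be the union of the $B_j$ and of $\{|y-\omega|<2c_0h\}$. On $\Sp'$, the functions $R$ and $\D R$ are bounded, up to logarithms, by
\[
\sum_j\bar V_j^4(|\psi_j|+|\D\psi_j|)+|\psi|+|\D\psi|+1_B .
\]
Lemmas \ref{lem:W} and \ref{lem:linear} therefore give
\begin{equation}\label{R}
\int(|R|+|\D R|)|\varphi|\lesssim\sqrt h\,\eps\,\|\varphi\|_{H^1_0},\qquad
\int(|W|+|\D W|)^4\varphi^2\lesssim\|\varphi\|^2_{H^1_0}.
\end{equation}

Next, $\|5W^4-T^*T\|_{3/2}\to0$. Indeed, $\|\U^4-u_*^4\|_{3/2}\le C\sigma$, and the mixed terms are controlled by $\sum_j\int\bar V_j^{9/2}\lesssim\sum_j\delta_j^{3/4}\to0$. Also $\|W\|_6^3\lesssim\sqrt n$. Hence the map
\[
\phi\mapsto(W+\phi)^5-W^5-T^*T\phi
\]
has Lipschitz constant $o(1)$, from $H^1_0$ to $H^{-1}$, on the ball of radius $C\|R\|_{H^{-1}}\lesssim\sqrt h\,\eps$. Lemma \ref{lem:linear}, the contraction principle and the implicit function theorem give $\phi$.

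On $\ker\Pi T$ we have $E(W+\phi)-E(W)=\mathcal K(\phi)$, where
\[
\mathcal K(\phi)=-\int R\phi+\frac12\int(|\nabla\phi|^2-\lambda\phi^2)-\int\Big(\frac{(W+\phi)^6-W^6}6-W^5\phi\Big).
\]
At the solution, $\mathcal K'(\phi)=T^*c$ with $\|c\|\lesssim\sqrt h\,\eps$. Also $|\mathcal K(\phi)|\lesssim h\eps^2$ by \eqref{R}.

To differentiate, write $\partial\phi=\D\phi-X\cdot\nabla\phi$. Both terms lie in $H^1_0$, by elliptic regularity. The explicit dependence of $\mathcal K$ on the parameters, together with the term $-X\cdot\nabla\phi$, gives the derivative of $\mathcal K$ when $\phi$ is transported by $X$. After a change of variables, this derivative involves only $\D R$, $\D W$ and $\nabla X$. By \eqref{R} it is $\lesssim h\eps^2$.

It remains to bound $\int T^*c\,\D\phi$. Choose smooth orthonormal bases of the summands of $\mathcal Z$, and multiply them by $A_j$. The resulting functions $Y$ satisfy
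\[
\int Y\phi=0,\qquad |Y|+|\D Y|\le\bar V_j^2\,k_j,\quad \|k_j\|_2\le C .
\]
Differentiating the constraint gives $\int Y\,\D\phi=-\int(\D Y+Y\operatorname{div}X)\phi$. By Lemma \ref{lem:linear}, the remaining term is at most $C\|c\|\,\|\phi\|_{H^1_0}\lesssim h\eps^2$.
\end{proof}

\begin{proposition}\label{prop:natural}
For $n$ large, if $(\ss,v)$ is a critical point of $\widetilde E$, then $W+\phi$ solves \eqref{BN}.
\end{proposition}

\begin{proof}
The functions $W$ and $\phi$ are defined for every nearby choice of $\Psi$ and of the satellites. They do not change if the satellites are rotated by $\mathsf R\in SO(4)$ and $\Psi$ is replaced by $\Psi\circ\mathsf R^{-1}$. Up to $o(1)$, infinitesimal rotations add a constant to $hs_j$, and arbitrary combinations of $\cos jh$ and $\sin jh$ to $hz_j$. So \eqref{gauge} is a slice transversal to this action, and $\widetilde E$ is critical with respect to all the parameters.

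Write $E'(W+\phi)=T^*c$. By nondegeneracy, we can vary $(\bar x,\varrho)$ and the satellites so that, as functions on $\R^3$, each signed bubble $\pm U_j$, including $U_*$, has velocity $c_j/(\sqrt5\,U_j^2)$. We claim that then
\[
\|\partial(-\Delta-\lambda)W-T^*c\|_{H^{-1}}=o(\|c\|).
\]

For the satellites, the only errors come from the cutoffs, and they are $o(\|c\|)$. On $\Sp$, the satellites move by a conformal field of size $C\|c\|$ and by their own motion. Hence
\[
\sum_j(|\dot a_j|+a_j|\dot\xi_j|)\le C\Big(\sigma+\sqrt{\delta_0}+\big(\textstyle\sum_j\delta_j\big)^{1/2}\Big)\|c\|=o(\|c\|).
\]
Lemma \ref{lem:outer} gives $\|L\dot w\|_{6/5}=o(\|c\|)$. Moreover $\chi_\omega Lw-u_*^5=o(1)$ in $L^2(\Sp)$, so its transport by the conformal field is $o(\|c\|)$ in $H^{-1}$. This proves the claim.

Differentiating the constraints along this velocity gives $|\int T^*c\,\partial\phi|\le C\|c\|^2\|\phi\|_{H^1_0}$. Therefore
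\[
0=\partial\widetilde E=\langle c,TKT^*c\rangle+o(\|c\|^2)=(1+o(1))\|c\|^2,
\]
and $c=0$.
\end{proof}

\section{Expansion of the reduced energy}\label{sec:exp}

Define
\[
\mathcal M=\tau(\bar x)\,t\quad(m=1),\qquad
\mathcal M=\tau(\bar x^1)t^1+\tau(\bar x^2)t^2+2G(\bar x^1,\bar x^2)\sqrt{t^1t^2}\quad(m=2),
\]
and
\begin{equation}\label{F}
\F(\ss)=2\pi\mathcal M+\sum_{i=1}^mb(\varsigma^i)^3\,(t^i)^6\,\G(\eta^i,\dd^i).
\end{equation}

\begin{lemma}\label{lem:energy}
There is a constant $C_n$ such that
\[
E(W)=C_n+\sum_{\rm clusters}\Big(\N-4\pi\sum_{i<j}a_ia_j\kappa(y_i,y_j)\Big)+4\pi\mu\eps\,\F_n(\ss,v)+O_*(h\eps^{3/2}).
\]
Here $\F_n=O_*(1)$, and $\F_n(\cdot,v)\to\F$ in $C^1$, uniformly in $v$.
\end{lemma}

\begin{proof}
\emph{Step 1: the nonlinear term.} Expand $W^6$ around $\U$ outside the balls $B_j$, and around $-V_j$ in $B_j$. On $\Sp'$ this gives
\[
\tfrac16W^6=(\U^5-V^5)W-\tfrac56(\U^6+V^6)+\text{error}.
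\]
The error is bounded by $\psi^2+\sum_j(\bar V_j^4\psi_j^2+\bar V_j+1_{B_j})$, up to logarithms, and its integral is $O_*(h\eps^2)$ by Lemma \ref{lem:W}. The rest of $\Omega$ and the region $\{\chi_\omega\neq1\}$ contribute $O_*(h^3)$. Since $\ell=O_*(\sqrt h)$, we also have $\int_{\Sp'}\ell\,(W-\U)=O_*(h\eps^2)$. Thus
\[
E(W)=-\frac12\int\ff\,K\ff+\int\ell\,\U+\frac56\int(\U^6+V^6)+O_*(h\eps^2).
\]

By \eqref{bracket}, $\int wV^5=\int pLw+O_*(h^2)$. Testing \eqref{outer} with $\U$ gives
\[
\int pLw=\int wLw-\int\U^6-\int\ell\,\U .
\]
Now insert $G=1/(4\pi|x-x'|)-H$, and use \eqref{moment} and \eqref{self}. We find
\begin{multline}\label{E1}
E(W)=C_n+\N-4\pi\sum_{0<i<j<n}a_ia_j\kappa(y_i,y_j)-4\pi(a_0+d_0\cdot\nabla)\varphi(\xi_0)\\
+\frac12\iint H\,\ff\,\ff+O_*(h\eps^2),
\end{multline}
where $\varphi=\sum_{j\ne0}a_j\kappa(\cdot,y_j)$. With two clusters, we add the two expressions and the term $\iint G\,\ff^1\ff^2$.

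\smallskip
\emph{Step 2: the dipole in the ring.} Apply Taylor's formula along the geodesic in \eqref{dipole}. The first order terms cancel, and
\[
(a_0+d_0\cdot\nabla)\varphi(\xi_0)=a_0\varphi(o)-\frac1{2a_0}\nabla^2\varphi(o)[d,d]+O_*(h\eps^{3/2}).
\]
The first term completes the sum over $i<j$. By dominated convergence,
\[
\frac{h^2}{\sigma}\nabla^2\varphi(o)\to2\zeta(3)\operatorname{diag}(2,-1,-1).
\]
So the second term contributes $4\pi\mu\eps$ times a function of size $O_*(1)$, which converges in $C^1$ to
\[
b^3t^6\,\zeta(3)(2\dd_1^2-|\dd_\perp|^2).
\]

\smallskip
\emph{Step 3: the domain.} On the support of $\ff\otimes\ff$, the function $H-\tau(\bar x)$ is $O_*(\eps)$ and has Lipschitz constant $O_*(1)$. By \eqref{Hexp} and \eqref{mass},
\[
\iint H\,\ff\,\ff=\tau(\bar x)\Big(\int\ff\,dx\Big)^2+\frac\lambda{8\pi}\iint|x-x'|f_0(x)f_0(x')+O_*(h\eps^2).
\]
Similarly, $\iint G\,\ff^1\ff^2=G(\bar x^1,\bar x^2)\int\ff^1\int\ff^2+O_*(h\eps^2)$.

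On $\Sp$, the last double integral is $\iint J^2(y)J^2(y')|y-y'|V_0^5(y)V_0^5(y')$. We may freeze $J$ at $\xi_0$, with relative error $O_*(\delta_0/h)$. By the definition of $b$, its contribution to $E(W)$ is
\[
-\frac\lambda2J(\xi_0)^4\,b(\varsigma)|d|^{4/3}\big(1+O_*(\eps)\big)
=-4\pi\mu\eps\,\frac\lambda{8\pi}\,\frac{b^3t^6|\dd|^{4/3}}{|\eta|^4\Theta(\eta)^4}\big(1+O_*(\sqrt\eps)\big).
\]
Here we used $(\sigma h^2\sqrt\eps)^{4/3}=h^2\eps^4$ and $\eps^6=\mu\eps$.

Finally, by \eqref{moment} and Lemma \ref{lem:outer},
\[
(L^{-1}\ff)(\omega)=\sigma\Sigma_0-\sum_ja_j\kappa(\omega,y_j)+O_*(\sqrt\eps)=-\sigma\Theta_n(\eta,v)+O_*(\sqrt\eps),
\]
which defines $\Theta_n=O_*(1)$. At $v=0$, the terms of $\Theta_n$ converge in $C^1$ to those of $\Theta$, and are dominated by $C(1+|j|)^{-2}$. The effect of $v$ in $C^1$ is at most
\[
C\sum_j\Big(\frac{|\alpha_j|}{1+|j|}+\frac{\|v\|}{(1+|j|)^{3/2}}\Big)\le C\|v\| .
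\]
Hence $\Theta_n\to\Theta$ in $C^1$. By \eqref{charge},
\[
\int\ff\,dx=-4\pi\sqrt{\mu\eps t}\,\Big(\frac{\Theta_n}{\Theta}+O_*(\sqrt\eps)\Big).
\]
These terms therefore contribute $4\pi\mu\eps$ times a function converging to $2\pi\mathcal M$. Adding the three contributions gives \eqref{F}.
\end{proof}

We use the splitting $v=v^++v^-$ and the Euclidean norm $|\cdot|$ of Lemma \ref{lem:ring}.

\begin{proposition}\label{prop:exp}
Uniformly in the parameters,
\begin{equation}\label{slow}
\nabla_\ss\widetilde E=4\pi\mu\eps\,(\nabla\F+o(1)).
\end{equation}
For the ring variables of each cluster,
\begin{equation}\label{fast}
\partial_v\widetilde E[\dot v]=4\pi\mu\Big(\langle v^+,\dot v^+\rangle-\langle v^-,\dot v^-\rangle+O\big(\sqrt\sigma\,\|v\|_*+n^{-1/6}\big)\|\dot v\|_*\Big).
\end{equation}
\end{proposition}

\begin{proof}
We differentiate the expansions of Proposition \ref{prop:phi} and Lemma \ref{lem:energy}. Their errors are $o(\mu\eps)$. The slow variables do not affect $a_j$ or $y_j$. They enter $\N$ only through $\xi_0$, and $a_0|\dot\xi_0|\le Ch^2$. So Lemma \ref{lem:outer}(iii) gives \eqref{slow}.

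For a ring velocity, $\sum_j(|\dot a_j|+a_j|\dot\xi_j|)\le C\sigma\sqrt h\,\|\dot v\|$. The same lemma gives
\[
\dot\N=4\pi\mu\Big(\Sigma_0\sum_j\dot\alpha_j+O\big(\sqrt\sigma\,\|v\|_*+\sqrt h/\sigma\big)\|\dot v\|\Big).
\]
Adding the derivative of the pair interaction, we obtain $4\pi\mu F'(v)[\dot v]$, up to this error. All remaining terms are $\lesssim\mu\eps\|\dot v\|$. Now apply Lemma \ref{lem:ring}, noting that $\|v\|\log n\le\sqrt\sigma$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Let $\gamma=-b_0^3\,\G(\eta_*,\dd_*)>0$, and consider
\[
\F_0(\bar x,t)=2\pi\mathcal M-\gamma\sum_{i=1}^m(t^i)^6 .
\]

\begin{proposition}\label{prop:main}
Assume either that $m=1$ and $\tau>0$, or that $m=2$, $\tau\ge0$ and $G>0$. Then, for every large odd $n$, $\widetilde E$ has a critical point.
\end{proposition}

\begin{proof}
In both cases, $\F_0(\bar x,\cdot)$ has negative definite Hessian on $(0,\infty)^m$, and it is positive for small $t$. Its maximum is attained at an interior point $t(\bar x)$. For $m=2$, this is because $\sqrt{t^1t^2}$ has infinite slope on the axes. So $t(\bar x)$ and $\jmath(\bar x)=\F_0(\bar x,t(\bar x))$ are smooth.

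Moreover, $\jmath\to+\infty$ when a point approaches $\partial\Omega$, or when the two points collide. Choose a regular value $\jmath_1>\min\jmath$. The set $\{\jmath\le\jmath_1\}$ is a compact manifold with boundary.

Use $t-t(\bar x)$ as a coordinate, in a small closed ball. Then $\F_0$ strictly decreases outward on the boundary of this ball, and strictly decreases inward on $\{\jmath=\jmath_1\}$.

For each cluster, take Morse coordinates for $\G$ at $(\eta_*,\dd_*)$, in a product of two small closed balls. On the boundary of the first, $\F$ strictly decreases inward. On the boundary of the second, it strictly decreases outward. Let $\varsigma$ range in $\{b\le b_1\}$, where $b_1>b_0$ is a regular value. Since $\G<0$, $\F$ strictly decreases outward on $\{b=b_1\}$. If the Morse balls and $b_1-b_0$ are small, then $\F$ is $C^1$-close to $\F_0$ in $(\bar x,t)$, and the two conditions of the previous paragraph hold for $\F$. The variables $O$ range in the closed manifold $SO(3)$.

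All these sets are independent of $n$. By \eqref{slow}, $\widetilde E$ satisfies the same boundary conditions for large $n$.

Finally, let $|v^+|,|v^-|\le n^{-1/10}$ for each cluster. By \eqref{fast}, $\widetilde E$ strictly decreases inward on the boundary of the first ball, and outward on the boundary of the second. Lemma \ref{lem:top} gives a critical point.
\end{proof}

By Proposition \ref{prop:natural}, these critical points give solutions $u_n=W+\phi$ of \eqref{BN}. By Lemma \ref{lem:W}, each cluster contains a main bubble and satellites of the opposite sign. Since $\|\phi\|_6\to0$, $u_n$ changes sign. The interaction terms in \eqref{E1} are $O(\sigma)$, and $\N=\frac13S^{3/2}+o(1)$. Hence
\begin{equation}\label{level}
E(u_n)=m\Big(\frac n3S^{3/2}+\frac13\int_{\R^3}Q^6\Big)+o(1).
\end{equation}

\subsection{Proof of Theorem \ref{main2}}
Apply Proposition \ref{prop:main} with $m=1$. Here $\jmath$ is a constant multiple of $\tau^{6/5}$. Letting $\jmath_1\downarrow\min\jmath$ slowly with $n$, we obtain centers $x_n$ with $\tau(x_n)\to\min\tau$. The remaining assertions follow from \eqref{level}, from Lemma \ref{lem:W}(i), and from $\eps=o(n^{-1/5})$. \qed

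\subsection{Proof of Theorem \ref{main1}}
Let
\[
\nu=\sup\Big\{\int fKf:\ \|f\|_{6/5}=1\Big\}.
\]
Test this with the fifth power of a standard bubble of scale $\delta$, centered at $x$ and cut off. The quotient equals $S^{-1}-c\,\tau(x)\delta+o(\delta)$, with $c>0$. Thus
\begin{equation}\label{test}
\min\tau<0\quad\Longrightarrow\quad\nu>S^{-1}.
\end{equation}
For $\lambda<\lambda_1$ we have $\nu=S_\lambda^{-1}$ by duality, and $G>0$. If $\lambda\le\lambda_*$, then $S_\lambda=S$, and so $\tau\ge0$. Proposition \ref{prop:main} applies with $m=2$, and \eqref{level} concludes the proof. \qed

\subsection{Proof of Corollary \ref{cor}}
For $\lambda<\lambda_1$, use Theorem \ref{main1} and \cite{BN}. Between consecutive eigenvalues,
\[
\partial_\lambda\tau(x)=-\int G(x,\cdot)^2<0,
\]
so $\min\tau$ vanishes for at most one $\lambda$. If it is positive, Theorem \ref{main2} applies.

If it is negative, the following standard argument gives a solution; compare \cite{CP}. By Ekeland's principle, there is a maximizing sequence $f_k$ for $\nu$ with
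\[
Kf_k-\nu|f_k|^{-4/5}f_k\to0\quad\text{in }L^6 .
\]
Along a subsequence, $f_k\to f$ weakly and almost everywhere. Put $\vartheta=\|f\|_{6/5}^{6/5}$. The operator $K-(-\Delta)^{-1}$ is compact from $L^{6/5}$ to $L^6$, so the Brezis--Lieb lemma gives
\[
\nu\le\nu\vartheta^{5/3}+S^{-1}(1-\vartheta)^{5/3}.
\]
By \eqref{test}, $\vartheta=1$. Hence $f$ is a maximizer, and a multiple of $Kf$ solves \eqref{BN}. \qed

\appendix
\section{Auxiliary estimates}\label{sec:app}

\begin{lemma}\label{lem:ring}
Let
\[
F(v)=\Sigma_0\sum_j\alpha_j-\sum_{i<j}(1+\alpha_i)(1+\alpha_j)\,h\kappa(y_i,y_j).
\]
Then $F'(0)=0$, and $|F''(v)[\dot v,\dot v']|\le C\log n\,\|\dot v\|\|\dot v'\|$. On the space \eqref{gauge} there are a Euclidean norm $|\cdot|$, uniformly equivalent to $\|\cdot\|_*$, and an orthogonal splitting $v=v^++v^-$, such that
\[
F'(v)[\dot v]=\langle v^+,\dot v^+\rangle-\langle v^-,\dot v^-\rangle+O(\log n\,\|v\|^2\|\dot v\|).
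\]
\end{lemma}

\begin{proof}
The term joining $j$ and $j+l$, with $0<l<n/2$, is $l^{-1}$ times a uniformly smooth function of
\[
\alpha_j,\quad\alpha_{j+l},\quad(s_{j+l}-s_j)/l,\quad(z_{j+l}-z_j)/l,\quad hz_j,\quad hz_{j+l}.
\]
As sequences in $j$, these have $\ell^2$ norm at most $C\|v\|$. So the second and third derivatives of $F$ are $O(\log n)$. The first derivative vanishes at $0$, by symmetry and the definition of $\Sigma_0$. It remains to study the quadratic part.

Let $g(\vartheta)=h/(2\sin(\vartheta/2))$ and $D_k(\vartheta)=\sin(k\vartheta/2)/\sin(\vartheta/2)$. Below, unmarked sums run over $\vartheta=lh$, $0<l<n$. In Fourier variables, the quadratic part is
\[
-\frac12\Sigma_0|\hat\alpha_0|^2-\frac12\sum_{k\ne0}\Big(\Sigma_k|\hat\alpha_k|^2-2P_k\operatorname{Re}\,\overline{\hat\alpha_k}(\hat\alpha_k+\hat\beta_k)+R_k|\hat\alpha_k+\hat\beta_k|^2\Big)+\frac{h^2}4\sum_kT_k|\hat z_k|^2,
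\]
where
\[
P_k=-\frac1k\sum g'\sin k\vartheta,\qquad R_k=\frac1{k^2}\sum g''(1-\cos k\vartheta),\qquad T_k=\sum g\,(D_k^2-1).
\]

Let $0<k<n/2$. We have $g'=-\frac12\cot(\vartheta/2)\,g$ and $g''=(\frac12\csc^2(\vartheta/2)-\frac14)\,g$. Expanding the Dirichlet and Fej\'er kernels,
\[
kP_k=\frac{\Sigma_0+\Sigma_k}2+\sum_{0<l<k}\Sigma_l,\qquad
k^2R_k=\sum_{|l|<k}(k-|l|)\Sigma_l-\frac{\Sigma_0-\Sigma_k}4 .
\]
Moreover, $\Sigma_l-\Sigma_{l+1}=h\cot((l+\frac12)h/2)$. Put $\varpi_l=(l+\frac12)(\Sigma_l-\Sigma_{l+1})$. For $0\le l<k$ this lies in $(0,2]$, and it is bounded below for $l\le k/2$. Summation by parts gives
\[
\Sigma_k-2P_k+R_k=-\frac1{k^2}\sum_{l=0}^{k-1}(l+\tfrac12)\varpi_l,\qquad
R_k-P_k=\frac1{k^2}\sum_{l=0}^{k-1}(k-l-\tfrac12)\varpi_l .
\]
The first quantity lies in $[-1,-c]$, and the second in $[0,1]$. Since $g''\asymp h^{-2}|l|^{-3}$, we also have $R_k\asymp\Lambda_k$.

Thus the longitudinal block is positive of order $1$ in $\hat\alpha_k$, is negative of order $\Lambda_k$ in $\hat\beta_k$, and has a bounded cross term. Completing the square, it is uniformly nondegenerate for the norm $|\hat\alpha_k|^2+\Lambda_k|\hat\beta_k|^2$.

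For the transversal part, $T_0=-\Sigma_0$ and $T_{\pm1}=0$. We have $\sum gD_k^2\asymp k^2\Lambda_k$ for $k\geq1$, while $\Sigma_0\le C(1+\log k)\Lambda_k$. So $T_k\asymp k^2\Lambda_k$ for $k\ge k_0$, with $k_0$ independent of $n$. For $2\le k<k_0$, the same follows from $T_k=(k^2-1)\Sigma_0+O(1)$.

Finally, \eqref{gauge} determines $\hat s_0$ and gives $2\hat z_{\pm1}=-\sum_{k\ne\pm1}\hat z_k$. By the Cauchy--Schwarz inequality, the contribution of $\hat z_{\pm1}$ to $\|v\|_*$ is controlled by the other modes. The quadratic part is therefore uniformly nondegenerate for $\|\cdot\|_*$, which gives the splitting.
\end{proof}

\begin{lemma}\label{lem:outer}
Let $p=\sum_ja_j\kappa_h(\cdot,\xi_j)$, and put $\Delta_n=\sigma^{3/2}h^{1/2}\|v\|_*+h$.
\begin{enumerate}
\item[(i)] $\|p\|_\infty+\|w\|_{C^1}\le C$ and $\|p\|_{10}+\|w-u_*\|_\infty\le C\sigma$.
\item[(ii)] $|w(\xi_j)-\sigma\Sigma_0|+|\nabla w(\xi_j)|+|\ell|\le C\Delta_n$ for every $j$.
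\item[(iii)] For any variation of the charges and centers, with $\Xi=\sum_j(|\dot a_j|+a_j|\dot\xi_j|)$,
\[
\|L\dot w\|_{6/5}+|\dot\ell|\le C\Xi,\qquad \|\dot w\|_\infty\le C\Xi\log n,\qquad
\dot\N=4\pi\sigma\Sigma_0\sum_j\dot a_j+O(\Delta_n\Xi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $p\le C\sigma\log(2+1/(h+\rho))$ and \eqref{outer}.

For (ii), let $\bar\alpha$ be the mean of $\alpha$. Divide $\R/2\pi\mathbb Z$ into consecutive arcs of lengths $h(1+\alpha_i)/(1+\bar\alpha)$, with right endpoints $t_i$. Let $Y(t)=\xi_i$ on the $i$-th arc. Then
\[
p=\sigma(1+\bar\alpha)\int\kappa_h(\cdot,Y(t))\,dt .
\]

Let $\mathrm e$ be the sequence with mean zero and Fourier coefficients $\hat\beta_k/(ikh)$. Put $A=\sqrt{\sigma h}\,\|v\|_*$. We have $\sum_k(1+|k|)^{-3/2}\Lambda_k^{-1}\le C\sigma$. By the Cauchy--Schwarz inequality, $h\mathrm e_i$ and $hz_i$, as functions of $ih$, have $C^{1/4}$ norm at most $CA$. Also $|\bar\alpha|\le CA$.

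The multiplier $(ikh)^{-1}-(1-e^{-ikh})^{-1}$ is bounded. So $s-\mathrm e$ differs from the partial sums of $\alpha-\bar\alpha$ by a constant plus $O(1)$. It follows that the increment of $h(i+s_i)-t_i$ between $j$ and $i$ is $O(A|t_i-t_j|^{1/4}+h)$.

Fix $j$. Choose $\mathsf R\in SO(4)$ with $\mathsf R\,\Gamma(h(j+s_j))=\xi_j$ and $|\mathsf R-\mathrm{Id}|\le C(A+h)$. Set $Y^0(t)=\mathsf R\,\Gamma(t-t_j+h(j+s_j))$. Then
\[
|Y-Y^0|\le C\big(A|t-t_j|^{1/4}+h\big).
\]
The difference $p'=p-p^0\circ\mathsf R^{-1}$ satisfies
\[
|p'|\le C\sigma\int\Big(A\,\kappa_h(\cdot,Y)+|Y-Y^0|\big(\kappa_h^2(\cdot,Y)+\kappa_h^2(\cdot,Y^0)\big)\Big)dt .
\]
We use the elementary bounds
\[
\int\kappa(y,\cdot)\,\kappa_h^2(\cdot,Y)+\int\kappa^2(y,\cdot)\,\kappa_h(\cdot,Y)\le C\log\big(2+\kappa_h(y,Y)\big),\qquad
\int\kappa^2(y,\cdot)\,\kappa_h^2(\cdot,Y)\le C\kappa_h(y,Y).
\]
Both $\kappa_h(\xi_j,Y(t))$ and $\kappa_h(\xi_j,Y^0(t))$ are at most $C/(h+|t-t_j|)$. Hence
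\begin{equation}\label{pprime}
\sup_y\int\kappa(y,\cdot)|p'|+\int\kappa^2(\xi_j,\cdot)|p'|\le C\sigma(A+h\log n)\le C\Delta_n .
\end{equation}

The function $w'=w-w^0\circ\mathsf R^{-1}$ solves
\[
(-\Delta_\Sp-3)w'=(\mathcal V-5u_*^4)w'-\mathcal Vp'+\ell,
\]
where $|\mathcal V|\le C$ and $\|\mathcal V-5u_*^4\|_2\le C\sigma$. The inverse of $-\Delta_\Sp-3$ on the complement of its null space has a kernel bounded by $C\kappa$. So \eqref{pprime} gives $\|w'\|_\infty+|\ell|\le C\Delta_n$. Differentiating $w'=L^{-1}(\mathcal V(w'-p')+\ell)$ at $\xi_j$ then gives $|\nabla w'(\xi_j)|\le C\Delta_n$. Together with \eqref{sigma}, this proves (ii).

For (iii), we have $|\dot p|\le C\sum_j(|\dot a_j|\kappa_h+a_j|\dot\xi_j|\kappa_h^2)$. Hence $\|\dot p\|_{6/5}\le C\Xi$ and $\int\kappa(y,\cdot)|\dot p|\le C\Xi\log n$. The linearization of \eqref{outer} gives the first two bounds. Next,
\[
\dot\N=\int\U^5\dot p=4\pi\sum_j(\dot a_j+a_j\dot\xi_j\cdot\nabla)\tilde w(\xi_j),\qquad
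\tilde w(y)=\frac1{4\pi}\int\kappa_h(y,\cdot)\,\U^5 .
\]
Since $\|\tilde w-w\|_{C^1}\le C(h+|\ell|)$, the last assertion follows from (ii).
\end{proof}

\begin{lemma}\label{lem:G}
The function $\G$ has a nondegenerate critical point $(\eta_*,\dd_*)$ with $\eta_*\in(1,2)e$, $\dd_*\in(0,\infty)e$, $\Theta(\eta_*)>0$ and $\G(\eta_*,\dd_*)<0$.
\end{lemma}

\begin{proof}
On $(1,2)$, the function $t\mapsto\Theta(te)$ is convex and symmetric about $3/2$, where it equals $4\log2>0$. The function $t\,\Theta(te)$ tends to $+\infty$ at both endpoints, and its second derivative is
\[
\sum_{l\ge1}2l\big(|t-l|^{-3}-(t+l)^{-3}\big)>0 .
\]
By axial symmetry, its minimum point $\eta_*$ is a critical point of $|\eta|\Theta(\eta)$ in $\R^3$. By the Kelvin transform, this function is harmonic in the variable $\eta/|\eta|^2$. So its Hessian at $\eta_*$ is traceless, axially symmetric and nonzero, hence nondegenerate.

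Along $(0,\infty)e$, the function $\G(\eta_*,\cdot)$ has the form $c_1t^2-c_2t^{4/3}$ with $c_1,c_2>0$. It has a nondegenerate minimum $\dd_*$, with negative value. The Hessian in $\dd_\perp$ is negative definite, and the mixed derivatives vanish at $(\eta_*,\dd_*)$.
\end{proof}

The last lemma is a form of Wa\.zewski's retraction principle.

\begin{lemma}\label{lem:top}
Let $\mathcal X$ and $\mathcal Y$ be finite products of nonempty compact manifolds, possibly with boundary, and let $f$ be $C^1$ near $\mathcal X\times\mathcal Y$. Suppose that, at each point where a factor is at its boundary, $f$ strictly decreases along some vector tangent to that factor. Suppose that this vector points strictly inward for the factors of $\mathcal X$, and strictly outward for those of $\mathcal Y$. Then $f$ has an interior critical point.
\end{lemma}

\begin{proof}
Assume that it has none. At a corner, add the vectors of the factors involved. A partition of unity gives a smooth vector field along which $f$ decreases at a uniform rate. It points strictly inward on the faces of $\mathcal X$ and strictly outward on those of $\mathcal Y$.

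Fix an interior point $x$ of $\mathcal X$. Every trajectory starting in $\{x\}\times\mathcal Y$ leaves in finite time, transversally, through $\mathcal X\times\partial\mathcal Y$. The $\mathcal Y$-component of the exit point is a continuous retraction of $\mathcal Y$ onto $\partial\mathcal Y$. A compact manifold does not retract onto its boundary, as homology modulo $2$ shows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991), 18--24.
\bibitem{Brezis} H. Brezis, Some of my favorite open problems, \emph{Rend. Lincei Mat. Appl.} 34 (2023), 307--335.
\bibitem{BN} H. Brezis, L. Nirenberg, Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents, \emph{Comm. Pure Appl. Math.} 36 (1983), 437--477.
\bibitem{CFP} A. Capozzi, D. Fortunato, G. Palmieri, An existence result for nonlinear elliptic problems involving critical Sobolev exponent, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2 (1985), 463--470.
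\bibitem{CP} H. Cheikh Ali, B. Premoselli, preprint on least energy solutions of the non-coercive Brezis--Nirenberg problem in dimension three, 2025.
\bibitem{DDM} M. del Pino, J. Dolbeault, M. Musso, The Brezis--Nirenberg problem near criticality in dimension 3, \emph{J. Math. Pures Appl.} 83 (2004), 1405--1456.
\bibitem{DMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, Large energy entire solutions for the Yamabe equation, \emph{J. Differential Equations} 251 (2011), 2568--2597.
\bibitem{DS} G. Devillanova, S. Solimini, Concentration estimates and multiple solutions to elliptic problems at critical growth, \emph{Adv. Differential Equations} 7 (2002), 1257--1280.
\bibitem{Druet} O. Druet, Elliptic equations with critical Sobolev exponents in dimension 3, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 19 (2002), 125--142.
\bibitem{Han} Z.-C. Han, Asymptotic approach to singular solutions for nonlinear elliptic equations involving critical Sobolev exponent, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 8 (1991), 159--174.
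\bibitem{HLWW} R. He, X. Liu, J. Wei, Y. Wu, A refined blow-up analysis of the Brezis--Nirenberg equation and its application: the one-bubble case for $N\ge4$, arXiv:2607.11132.
\bibitem{MS} M. Musso, D. Salazar, Multispike solutions for the Brezis--Nirenberg problem in dimension three, \emph{J. Differential Equations} 264 (2018), 6663--6709.
\bibitem{MW} M. Musso, J. Wei, Nondegeneracy of nodal solutions to the critical Yamabe problem, \emph{Comm. Math. Phys.} 340 (2015), 1049--1107.
\bibitem{PT} A. Pistoia, H. Tavares, Spiked solutions for Schr\"odinger systems with Sobolev critical exponent: the cases of competitive and weakly cooperative interactions, \emph{J. Fixed Point Theory Appl.} 19 (2017), 407--446.
\bibitem{Rey} O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent, \emph{J. Funct. Anal.} 89 (1990), 1--52.
\bibitem{SWY1} L. Sun, J. Wei, W. Yang, On Brezis' first open problem: a complete solution, arXiv:2503.06904.
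\bibitem{SWY2} L. Sun, J. Wei, W. Yang, On the 3-D Brezis--Nirenberg problem with small parameter, \emph{Commun. Contemp. Math.}
\bibitem{WY} J. Wei, S. Yan, Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$, \emph{J. Funct. Anal.} 258 (2010), 3048--3081.
\end{thebibliography}

\end{document}
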